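\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}
\newcommand{\T}{{\bf S}^1}
\newcommand{\dimH}{\dim_{\rm H}}

\title{Conformal measures for groups of circle diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The aim of this paper is to classify the conformal measures of a smooth group action on the circle, without any hyperbolicity assumption.

Let $G$ be a finitely generated group of orientation preserving diffeomorphisms of $\T={\bf R}/{\bf Z}$ with no finite orbit. It has a unique minimal set $\Lambda$, which is either the circle or a Cantor set. A Borel probability measure $\mu$ on $\Lambda$ is \emph{conformal of exponent $\delta$}, or \emph{$\delta$-conformal}, if
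\[ \mu(g(A))=\int_A g'(x)^{\delta}\,d\mu(x) \]
for all $g\in G$ and all Borel sets $A$. It is \emph{ergodic} if every $G$-invariant Borel set has measure $0$ or $1$.

Deroin, Kleptsyn and Navas \cite[Section 1.3]{DKN2} left open the problem of proving that conformal measures are ergodic in general. They also asked whether a Cantor minimal set always carries a conformal measure, and whether its Hausdorff measure is finite and nonzero. We address these questions for groups of class $C^3$. To state the result, put
\[ V(x)=\sup_{g\in G} g'(x)\in[1,\infty]. \]
A point with $V(x)=1$ is called \emph{non-expandable}.

\begin{thm}\label{main}
Let $G$ be a finitely generated group of orientation preserving $C^3$ circle diffeomorphisms with no invariant probability measure. Let $\Lambda$ be its minimal set and $\delta_0=\dimH\Lambda$.
\begin{enumerate}
\item There is a conformal measure of exponent $\delta_0$, and there is none of smaller exponent.
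\item Among the conformal measures of all exponents, at most one has no atoms. If it exists, it is ergodic, its exponent is $\delta_0$, and it is the only conformal measure with this exponent.
\item The set $\{x\in\Lambda: V(x)<\infty\}$ consists of finitely many orbits ${\cal O}_1,\dots,{\cal O}_m$, with $m\ge0$. Only finitely many points of $\Lambda$ are non-expandable.
\item The $\delta$-conformal measures that have an atom are exactly the convex combinations of the normalizations of those measures
\[ \sum_{x\in{\cal O}_i}V(x)^{-\delta}\,{\rm Dirac}_x,\qquad 1\le i\le m, \]
which are finite. For $\delta>1$ all of them are finite.
\end{enumerate}
\end{thm}

For Fuchsian groups this picture goes back to Patterson and Sullivan \cite{Pa,Su1,Su3}. Sullivan also proved uniqueness when $\Lambda$ has no non-expandable point (see \cite{Su2} and the account in \cite{DKN2}).

The closest earlier result is in \cite{DKN2}. There, uniqueness of the atomless conformal measure and finiteness of the set of non-expandable points are proved in class $C^2$ under a hypothesis called $(\star)$, or $(\Lambda\star)$ in the Cantor case. It requires each non-expandable point of $\Lambda$ to be, on each side, an isolated fixed point of an element of $G$. Without this hypothesis, \cite{DKN2} shows that atomless conformal measures with $\delta\le1$ are conservative. The hypothesis has been verified for real-analytic groups with a Cantor minimal set, and for several algebraic classes of minimal real-analytic groups \cite{DKN3,FK,Al}. We neither assume it nor prove it.

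Both kinds of measures in Theorem~\ref{main} occur. For instance, ${\rm PSL}_2({\bf Z})$ has the Lebesgue measure, and an atomic conformal measure of every exponent $\delta>1$ \cite{DKN2}. On a Cantor minimal set there need not be an atomless one \cite{HJX}. The Lebesgue measure itself is the case $\Lambda=\T$, $\delta=1$ of our statement. Its ergodicity is a separate and older topic (see \cite{Na,Cz}). Our concern is with arbitrary conformal measures, which may be singular and need not be doubling.

If $G$ has an invariant probability measure but no finite orbit, then one of its generators has irrational rotation number \cite{Na}. By Douady and Yoccoz \cite{DY}, that generator has exactly one conformal measure of each exponent. Uniqueness implies ergodicity, so Theorem~\ref{main} gives:

\begin{cor}
Let $G$ be any finitely generated group of orientation preserving $C^3$ circle diffeomorphisms with no finite orbit. Every atomless conformal measure on its minimal set is ergodic and is determined by its exponent.
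\end{cor}

Suppose that finitely many elements of $G$ map a closed arc onto pairwise disjoint subarcs, with derivatives less than $1$ on that arc. We call the limit set of this system of contractions a \emph{hyperbolic set}. The proof of Theorem~\ref{main} also yields:

\begin{cor}\label{dim}
For $G$ as in Theorem~\ref{main}, the number $\delta_0$ is the supremum of the Hausdorff dimensions of the hyperbolic sets contained in $\Lambda$. The $\delta_0$-dimensional Hausdorff measure of $\Lambda$ is finite.
\end{cor}

Dimension formulas of this kind are due to He, Jiao and Xu \cite{HJX} for real-analytic groups and under hypotheses of type $(\star)$. The Hausdorff measure can vanish, already for Fuchsian groups with cusps \cite{Su3}.

Our method comes from Prado's proof of ergodicity for unimodal polynomials \cite{Pr}. He pulls a small target back along the \emph{first} landing of an orbit, obtains bounded distortion from the fact that the landing is the first one, and transports densities with the conformal measure. A group has no puzzle pieces, so we replace their Markov property by the disjointness of certain rectangles in $\T\times\T$ (Lemma~\ref{landing}). This controls distortion only near the landing point. The main step, Lemma~\ref{mass}, bounds the mass of the surrounding region, where we have no such control. Three derivatives are needed in Lemma~\ref{cross}, and we do not settle the problem in class $C^2$.

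\section{Landings and combinatorics}

From now on $G$ is as in Theorem~\ref{main}, and $S$ is a finite symmetric generating set. We write $|x-y|$ for the distance on the circle and $B(x,r)$ for an open ball. A set is \emph{$r$-separated} if its mutual distances are at least $r$. A number $M$ has \emph{scale $j$} if $2^{-j-1}<M\le2^{-j}$.

The constants implied by $\lesssim$ and $\asymp$ may depend on $G$ and $S$, and on a measure $\mu$ or a number $D$ once these are fixed. They never depend on the target arc, the length of a word, or the scale.

\subsection{Expandable scales}

We need the following form of Sacksteder's theorem.

\begin{theorem}[\cite{DKN1}; see also \cite{Al}]
A finitely generated group of $C^1$ circle diffeomorphisms with no invariant probability measure contains an element with a hyperbolic fixed point in the minimal set.
\end{theorem}

We fix $\gamma\in G$ and $q\in\Lambda$ with $\gamma(q)=q$ and $\lambda=\gamma'(q)<1$. We also fix a small closed arc $U$ centered at $q$ on which $\gamma'<1$.

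\begin{definition}
Let $D\ge4$, $x\in\Lambda$ and $0<r\le1$. The pair $(x,r)$ is \emph{$D$-expandable} by $g\in G$ if
\[ D^{-1}\le r\,g'(y)\le D\qquad\text{for all } y\in B(x,r/D). \]
The point $x$ is \emph{conical} if, for some $D$, there are arbitrarily small $r$ for which $(x,r)$ is $D$-expandable. The conical points form an invariant Borel set $\Lambda_c$.
\end{definition}

Note that $g(B(x,r/D))$ then contains $B(gx,D^{-2})$.

\begin{lemma}\label{fixed}
There is $D$ such that $(q,r)$ is $D$-expandable for every $r\in(0,1]$. In particular, $V(\xi)\,|\xi-q|\gtrsim1$ for all $\xi\ne q$.
\end{lemma}

\begin{proof}
The lengths of the arcs $\gamma^k(U)$ are summable, so $(\gamma^k)'\asymp\lambda^k$ on $U$. Take $g=\gamma^{-k}$, where $\lambda^{k+1}<r\le\lambda^k$. For the second assertion use $r=2D|\xi-q|$ if this number is at most $1$, and use $V\ge1$ otherwise.
\end{proof}

Let $N_D(j)$ be the largest cardinality of a $2^{-j-1}$-separated set of points $x\in\Lambda$ for which $(x,2^{-j})$ is $D$-expandable. For such a set the balls $B(x,2^{-j}/D)$ are pairwise disjoint. Our substitute for the Poincar\'e series is
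\[ \Sigma_D(\delta)=\sum_{j\ge0}N_D(j)\,2^{-j\delta}. \]
Its exponent of convergence is $\delta_D=\limsup_{j} j^{-1}\log_2N_D(j)$.

\subsection{Cross-ratios}

For an open arc $J=(a,b)$ of length less than $1$, lifted to ${\bf R}$, let
\[ \rho_J(y)=\frac1{y-a}+\frac1{b-y} \]
be the density of its hyperbolic metric. The next estimates are a version of the usual cross-ratio inequalities (see \cite{MS}, and the Liouville cocycle in \cite{Na}).

\begin{lemma}\label{cross}
There is $C_0$ such that, for every $s\in S$,
\begin{align}
\left|\log\frac{\rho_{s(J)}(sy)\,s'(y)}{\rho_J(y)}\right|&\le C_0\,(y-a)(b-y)
&&\text{for } y\in J=(a,b), \label{cr1}\\
\left|\log\frac{s'(x)\,s'(y)\,|x-y|^2}{|sx-sy|^2}\right|&\le C_0\,|x-y|^2
&&\text{for } x\ne y \text{ in }\T. \label{cr2}
\end{align}
\end{lemma}

\begin{proof}
Lift $s$ to ${\bf R}$ and put
\[ F(x,y)=\log\frac{s(y)-s(x)}{y-x}=\log\int_0^1 s'(x+t(y-x))\,dt. \]
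This function is symmetric, of class $C^2$, and satisfies $F(x+1,y+1)=F(x,y)$. So $\partial_x\partial_yF$ is bounded on the strip $|x-y|\le1$.

The logarithm in \eqref{cr1} is $F(a,b)+F(y,y)-F(a,y)-F(y,b)$. Up to sign, this is the integral of $\partial_x\partial_yF$ over $[a,y]\times[y,b]$.

For nearby $x$ and $y$, the logarithm in \eqref{cr2} is $F(x,x)+F(y,y)-2F(x,y)$, which is the integral over $[x,y]^2$. For $x$ and $y$ at a definite distance, \eqref{cr2} holds because $s$ is bi-Lipschitz.
\end{proof}

\subsection{First landings}

Let $J$ be an open arc of length less than $1$ which meets $\Lambda$. By minimality the orbit of $q$ enters $J$. Let $n=n(J)\ge0$ be least such that $s_n\cdots s_1(q)\in J$ for some $s_1,\dots,s_n\in S$, and choose such a word. For $0\le k\le n$ put
\[ g_k=s_k\cdots s_1,\qquad p_k=g_k(q),\qquad J_k=g_kg_n^{-1}(J). \]
The point $p_k$ cuts $J_k$ into a left open arc $L_k$ and a right open arc $R_k$. Put
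\[ M_k=\min(|L_k|,|R_k|),\qquad r_k=M_0\,g_k'(q). \]
We call these data the \emph{landing chain} of $J$.

\begin{lemma}\label{landing}
There are $c>0$ and $D_0$ such that every landing chain has the following properties, where $T_k=g_k(B(q,cM_0))$.
\begin{enumerate}
\item If $k<l$, then $|p_k-p_l|\ge M_l$.
\item On $T_0$ we have $g_k'\asymp M_k/M_0$. In particular $r_k\asymp M_k$, and $|\xi-p_k|\gtrsim M_k$ for $\xi\notin T_k$.
\item Some element of $G$ has derivative $\asymp1/M_k$ on $T_k$. If $M_k$ has scale $j$, then $(p_k,2^{-j})$ is $D_0$-expandable.
\end{enumerate}
\end{lemma}

\begin{proof}
If $k<l$, then $p_k\notin J_l$. Otherwise the shorter word $s_n\cdots s_{l+1}s_k\cdots s_1$ would take $q$ into $J$. This proves (i).

It also shows that the rectangles $L_k\times R_k\subset\T\times\T$ are pairwise disjoint. Indeed, suppose that $(x,y)$ lies in the rectangles with indices $k<l$. The positively oriented arc from $x$ to $y$ then contains $p_k$ and is contained in $J_l$, which is impossible. Comparing areas, we get
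\begin{equation}\label{area}
\sum_{k=0}^n|L_k|\,|R_k|\le1.
\end{equation}

Suppose that $y\in J_k$ is at hyperbolic distance at most $1$ from $p_k$. The two arcs into which $y$ cuts $J_k$ then have lengths within a factor $e$ of $|L_k|$ and $|R_k|$. So $\rho_{J_k}(y)\asymp1/M_k$, and the right side of \eqref{cr1} is at most $A|L_k||R_k|$, where $A=e^2C_0$.

Let $T$ be the hyperbolic ball of radius $e^{-A}$ about $q$ in $J_0$. We claim that for $y\in T$
\[ \left|\log\frac{\rho_{J_k}(g_ky)\,g_k'(y)}{\rho_{J_0}(y)}\right|\le A\sum_{i<k}|L_i|\,|R_i|. \]
This is clear for $k=0$. If it holds for $k$, then by \eqref{area} the map $g_k$ expands hyperbolic lengths in $T$ by at most $e^A$. So $g_k(T)$ lies within hyperbolic distance $1$ of $p_k$, and \eqref{cr1} gives the claim for $k+1$.

It follows that $g_k'\asymp M_k/M_0$ on $T$. The ball $T$ contains $B(q,cM_0)$ whenever $c\le e^{-A}/4$. This proves (ii).

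If $c$ is small enough, Lemma~\ref{fixed} gives $f\in G$ with $f'\asymp1/M_0$ on $T_0$. Then $(fg_k^{-1})'\asymp1/M_k$ on $T_k$, and (iii) follows.
\end{proof}

We write $N=N_{D_0}$ and $\Sigma=\Sigma_{D_0}$. By (i), the points $p_k$ for which $M_k$ has scale $j$ are $2^{-j-1}$-separated. So, by (iii), every landing chain satisfies
\begin{equation}\label{chainsum}
\sum_{k=0}^nM_k^\delta\le\Sigma(\delta)\qquad(\delta>0).
\end{equation}

The closed ball with center $p_n$ and radius $M_n$ is the \emph{landing ball} of $J$. Its radius is at most $|J|/2$, and it contains an endpoint of $J$.

\begin{lemma}\label{cover}
There is a countable set $X\subset\Lambda$ such that every point of $\Lambda\setminus X$ lies in landing balls of arbitrarily small radius.

For each $j$, the union of all landing balls with radius of scale $j$ is covered by at most $N(j)$ balls $B(y,3M)$, where $y$ and $M$ are the center and the radius of one of them.
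\end{lemma}

\begin{proof}
For $r<1$, let $X_r$ be the set of points of $\Lambda$ which lie in no landing ball of radius at most $r$. Suppose that an arc of length $r$ contains three points $a<x<b$ of $X_r$. Then $(a,b)$ meets $\Lambda$, and its landing ball contains $a$ or $b$, a contradiction. So $X_r$ is finite, and we take $X=\bigcup_{i\ge2}X_{1/i}$.

For the second assertion, choose a maximal $2^{-j-1}$-separated set among the centers. It has at most $N(j)$ points by Lemma~\ref{landing}(iii).
\end{proof}

\section{Density Estimates}

In this section $\mu$ is a $\delta$-conformal measure on $\Lambda$. The first lemma is the analogue of Sullivan's shadow lemma \cite{Su1}.

\begin{lemma}\label{shadow}
\mbox{}
\begin{enumerate}
\item If $A$ is invariant and $\mu(A)>0$, then $\inf_{y\in\Lambda}\mu(A\cap B(y,\varepsilon))>0$ for each $\varepsilon>0$.
\item The exponent $\delta$ is positive.
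\item If $(x,r)$ is $D$-expandable, then $\mu(B(x,r/D))\asymp r^\delta$. Hence $\delta\ge\delta_D$, no conical point is an atom, and $\mu(B(q,r))\lesssim r^\delta$ for all $r>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Finitely many translates of any ball centered on $\Lambda$ cover $\Lambda$. So $A$ has positive measure in each such ball. To get a uniform bound, cover $\Lambda$ by finitely many such balls of radius $\varepsilon/2$.

(ii) If $\delta\le0$, then $\mu(\gamma^k(U))\ge\mu(U)>0$ for all $k$, so $q$ is an atom. The equation $\mu\{q\}=\lambda^\delta\mu\{q\}$ forces $\delta=0$. Then $\mu$ is invariant, which is excluded.

(iii) Let $g$ expand $(x,r)$. The image $g(B(x,r/D))$ has measure $\asymp1$ by (i), and $g'\asymp1/r$ on $B(x,r/D)$. This proves the estimate. Adding it over disjoint balls gives $N_D(j)\lesssim2^{j\delta}$. The assertion about atoms follows from (ii), and the last one from Lemma~\ref{fixed}.
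\end{proof}

Next comes the transport of density, as in \cite{Su2,Pr}.

\begin{lemma}\label{ergodic}
If $\mu(\Lambda_c)=1$, then $\mu$ is ergodic.
\end{lemma}

\begin{proof}
Let $A$ be invariant with $\mu(A)>0$. By the differentiation theorem for Radon measures \cite{Ma}, there is a conical point $x$ at which $A$ has $\mu$-density $1$. Fix $D$ such that $(x,r)$ is $D$-expandable for arbitrarily small $r$. If $g$ expands $(x,r)$, then
\[ \mu\bigl(B(gx,D^{-2})\setminus A\bigr)\lesssim r^{-\delta}\mu\bigl(B(x,r/D)\setminus A\bigr)
\lesssim\frac{\mu(B(x,r/D)\setminus A)}{\mu(B(x,r/D))}. \]
The right side tends to $0$ with $r$. By Lemma~\ref{shadow}(i), the invariant set $\Lambda\setminus A$ has measure zero.
\end{proof}

The following argument is modelled on a classical one for Kleinian groups (compare \cite{Ro}).

\begin{lemma}\label{converge}
If $\mu(\Lambda\setminus\Lambda_c)>0$, then $\Sigma(\delta)<\infty$.
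\end{lemma}

\begin{proof}
Write $D=D_0$. Let $E$ be the set of $y\in\Lambda$ such that no pair $(y,t)$ with $t\le t_0$ is $2D^2$-expandable. As $t_0$ decreases to $0$, these sets increase to a set containing $\Lambda\setminus\Lambda_c$. By Lemma~\ref{shadow}(i) and a finite cover of $\Lambda$, we can fix $t_0\in(0,1)$ so that
\[ \inf_{z\in\Lambda}\mu\bigl(E\cap B(z,1/(2D^2))\bigr)>0. \]
For each $D$-expandable pair $(x,r)$ choose an element $g$ expanding it, and put
\[ E(x,r)=B(x,r/(2D))\cap g^{-1}(E). \]
The image of $B(x,r/(2D))$ under $g$ contains $B(gx,1/(2D^2))$. Hence $\mu(E(x,r))\gtrsim r^\delta$.

Suppose that $y\in E(x,r)\cap E(\tilde x,\tilde r)$, with $t=\tilde r/r\le1$. Let $g$ and $\tilde g$ be the chosen elements. The bounds for $g'$ and for $\tilde g'$ both hold on $B(y,\tilde r/(2D))$, and the image of this ball under $g$ contains $B(gy,t/(2D^2))$. On the latter ball
\[ D^{-2}\le t\,(\tilde gg^{-1})'\le D^2. \]
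So $(gy,t)$ is $2D^2$-expandable. Since $gy\in E$, we must have $t>t_0$.

For each $j$ take a separated set realizing $N(j)$, and consider the corresponding sets $E(x,2^{-j})$. Those with the same $j$ are disjoint. Two of them can meet only if their indices $j$ differ by less than $\log_2(1/t_0)$. The whole family therefore has bounded multiplicity, and $\sum_jN(j)2^{-j\delta}\lesssim1$.
\end{proof}

Lemma~\ref{shadow} estimates the mass of the central part of a landing ball. To use Lemma~\ref{cover} we need the mass of the whole ball, and a priori most of it could be concentrated near an endpoint of $J$. The next lemma rules this out.

\begin{lemma}\label{mass}
Suppose that $\Sigma(\delta)<\infty$. Then every landing chain satisfies
\[ \mu(B(p_n,3M_n))\lesssim M_n^\delta. \]
\end{lemma}

\begin{proof}
Define
\[ P_k(\xi)=\frac{r_k}{|\xi-p_k|^2}\quad\text{for }\xi\notin T_k,\qquad
P_k=0\quad\text{on }T_k,\qquad \Theta_k=\int P_k^\delta\,d\mu. \]
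We will show that $\Theta_n\lesssim1$. This suffices: we have $P_n\gtrsim1/M_n$ on $B(p_n,3M_n)\setminus T_n$, and $\mu(T_n)\lesssim M_n^\delta$ by Lemma~\ref{landing}(iii).

Split the complement of $T_0$ into dyadic annuli around $q$. Lemma~\ref{shadow} gives
\[ \Theta_0\lesssim\sum_{i\ge0}\left(\frac{M_0}{(2^iM_0)^2}\right)^{\delta}(2^iM_0)^\delta\lesssim1. \]
Let $s=s_{k+1}$. Since $s(T_k)=T_{k+1}$ and $r_{k+1}=s'(p_k)r_k$, conformality gives
\[ \Theta_{k+1}=\int\bigl(P_{k+1}(s\xi)\,s'(\xi)\bigr)^\delta d\mu(\xi)
=\int_{\T\setminus T_k} P_k(\xi)^\delta\left(\frac{s'(p_k)\,s'(\xi)\,|\xi-p_k|^2}{|s\xi-sp_k|^2}\right)^{\delta}d\mu(\xi). \]
Therefore, by \eqref{cr2},
\begin{equation}\label{drift}
|\Theta_{k+1}-\Theta_k|\lesssim e_k,\qquad\text{where}\quad e_k=\int P_k(\xi)^\delta\,|\xi-p_k|^2\,d\mu(\xi).
\end{equation}

\noindent{\bf First case: $\delta\le1$.} The integrand in $e_k$ is at most $r_k^\delta|\xi-p_k|^{2-2\delta}\lesssim M_k^\delta$. By \eqref{chainsum}, $\sum_ke_k\lesssim\Sigma(\delta)$, and we are done.

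\medskip
\noindent{\bf Second case: $\delta>1$.} Let $\Theta^*=\max_k\Theta_k$, which is finite. Put
\[ \sigma=\min(1/4,\ \delta-1),\qquad t=\frac1{\delta-\sigma}\in(0,1]. \]
Then $\delta-1=(1-t)\delta+t\sigma$, so H\"older's inequality gives
\begin{equation}\label{holder}
e_k=r_k\int P_k^{\delta-1}d\mu\ \lesssim\ (\Theta^*)^{1-t}\,M_k\left(\int P_k^\sigma\,d\mu\right)^{t}.
\end{equation}
Let $K_j$ be the set of indices $k$ for which $M_k$ has scale $j$. The points $p_k$ with $k\in K_j$ are $2^{-j-1}$-separated, so $\#K_j\le2^{j+1}$. Moreover, $P_k(\xi)\neq0$ implies $|\xi-p_k|\gtrsim2^{-j}$. Ordering these points by their distance from a given $\xi$, we get
\[ \sum_{k\in K_j}P_k(\xi)^\sigma\lesssim\sum_{i=1}^{2^{j+1}}\left(\frac{2^j}{i^2}\right)^{\sigma}\lesssim2^{j(1-\sigma)}. \]
Integrate with respect to $\mu$. Since $u\mapsto u^t$ is concave and $2^{-j}\#K_j\le2$, we obtain
\[ \sum_{k\in K_j}M_k\left(\int P_k^\sigma\,d\mu\right)^{t}
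\lesssim\left(2^{-j}\sum_{k\in K_j}\int P_k^\sigma\,d\mu\right)^{t}\lesssim2^{-j\sigma t}. \]
This is summable in $j$. By \eqref{drift} and \eqref{holder}, $\Theta^*\lesssim1+(\Theta^*)^{1-t}$. Since $t>0$, it follows that $\Theta^*\lesssim1$.
\end{proof}

\section{Proof of Theorem 1}

\subsection{The minimal exponent}

The lower bound in the next lemma follows the method of Bishop and Jones \cite{BJ}.

\begin{lemma}\label{exponent}
For every $D\ge D_0$ we have $\delta_D=\delta_0$. This number is the supremum of the dimensions of the hyperbolic sets contained in $\Lambda$.
\end{lemma}

\begin{proof}
Lemma~\ref{cover} gives $\dimH\Lambda\le\delta_{D_0}$, and clearly $\delta_{D_0}\le\delta_D$. It remains to find hyperbolic sets in $\Lambda$ whose dimensions approach $\delta_D$.

For each $y\in\Lambda$, some element of the form $f\gamma^i$ maps $U$ into $B(y,D^{-2})$. By compactness these elements can be taken from a finite set $\Phi$. Similarly, there are $\varepsilon>0$ and a finite set $\Psi\subset G$ such that each ball $B(x,\varepsilon)$, $x\in\Lambda$, is mapped into $U$ by an element of $\Psi$.

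Let $r=2^{-j}<\varepsilon$, and take a separated set realizing $N_D(j)$. A single $\psi\in\Psi$ serves for at least $N_D(j)/\#\Psi$ of its points. For such a point $x$, let $g_x$ expand $(x,r)$, and choose $\varphi_x\in\Phi$ with $\varphi_x(U)\subset B(g_xx,D^{-2})$. The maps $\psi g_x^{-1}\varphi_x$ send $U$ onto disjoint subarcs of $U$. Their derivatives lie between $r/C$ and $Cr$, with $C$ independent of $j$.

For large $j$ these maps define a hyperbolic set. It lies in the closure of the orbit of $q$, hence in $\Lambda$. By the standard bound for contractions with disjoint images \cite[Chapter 9]{Fa}, its dimension is at least
\[ \frac{\log(N_D(j)/\#\Psi)}{\log(C2^j)}. \]
The upper limit of these numbers is $\delta_D$.
\end{proof}

We now prove part (i). By Lemmas~\ref{shadow} and~\ref{exponent}, no conformal measure has exponent less than $\delta_0$. If $\Lambda=\T$, the Lebesgue measure has exponent $\delta_0=1$.

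Suppose that $\Lambda$ is a Cantor set. Let $\cal I$ be the orbit of one gap $I_0$ of $\Lambda$. It is infinite, because $G$ has no finite orbit. Let $x_I$ be the left endpoint of $I$, and let $\beta$ be the exponent of convergence of $\sum_{I\in{\cal I}}|I|^t$.

We apply Patterson's construction to these gaps. By \cite[Lemma 3.1]{Pa} there is a positive function $\vartheta$ such that $\sum\vartheta(|I|)|I|^t$ converges for $t>\beta$ and diverges at $t=\beta$, while $\vartheta(au)/\vartheta(u)\to1$ as $u\to0$, locally uniformly in $a>0$. Normalize the measures
\[ \sum_{I\in{\cal I}}\vartheta(|I|)\,|I|^t\,{\rm Dirac}_{x_I}, \]
and let $\mu$ be a weak accumulation point as $t$ decreases to $\beta$. The normalized weight of each fixed gap tends to zero. Each $g\in G$ permutes $\cal I$, and $|g(I)|/|I|-g'(x_I)\to0$ as $|I|\to0$. Hence $\int\varphi\circ g^{-1}\,d\mu=\int\varphi\,(g')^\beta\,d\mu$ for every continuous $\varphi$. So $\mu$ is $\beta$-conformal, and in particular $\beta\ge\delta_0$.

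For the opposite inequality, let $g_I$ be a shortest word with $g_I(I_0)=I$. The intermediate images of $I_0$ are distinct gaps, so their total length is at most $1$. By Schwartz's distortion lemma (see \cite{Na,DKN2}), the maps $g_I$ have uniformly bounded distortion on a fixed neighborhood of $\overline{I_0}$. Thus $g_I'\asymp|I|$ there. So there is $D\geq D_0$ such that $(x_I,2^{-j})$ is $D$-expandable by $g_I^{-1}$ whenever $|I|$ has scale $j$. The left endpoints of these gaps are $2^{-j-1}$-separated, so there are at most $N_D(j)$ of them. Therefore $\beta\le\delta_D=\delta_0$, and (i) is proved.

This also completes the proof of Corollary~\ref{dim}, whose first assertion is in Lemma~\ref{exponent}. Let $\mu$ be $\delta_0$-conformal. If $x$ lies in a landing ball of radius $M$, then $\mu(B(x,3M))\gtrsim M^{\delta_0}$ by Lemmas~\ref{landing}(iii) and~\ref{shadow}(iii). So the upper $\delta_0$-density of $\mu$ is bounded below on $\Lambda\setminus X$, and this set has finite Hausdorff measure \cite[Theorem 6.9]{Ma}. The countable set $X$ contributes nothing, since $\delta_0>0$ by Lemma~\ref{shadow}(ii).

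\subsection{The atomless case}

Let $\mu$ be a $\delta$-conformal measure. There are two possibilities.

\medskip
\noindent{\bf The series $\Sigma(\delta)$ converges.} By Lemmas~\ref{cover} and~\ref{mass}, the landing balls with radius of scale $j$ lie in a set of measure $\lesssim N(j)2^{-j\delta}$. These bounds are summable, so $\mu(\Lambda\setminus X)=0$ by the Borel--Cantelli lemma. Thus $\mu$ is purely atomic.

\medskip
\noindent{\bf The series $\Sigma(\delta)$ diverges.} Then $\delta\le\delta_0$ by Lemma~\ref{exponent}, and so $\delta=\delta_0$. By Lemma~\ref{converge}, every $\delta_0$-conformal measure is carried by $\Lambda_c$. It is therefore atomless by Lemma~\ref{shadow}, and ergodic by Lemma~\ref{ergodic}.

If $\mu_1$ and $\mu_2$ are two such measures, then $\nu=(\mu_1+\mu_2)/2$ is a third. The density $d\mu_1/d\nu$ is $G$-invariant almost everywhere, hence constant. So $\mu_1=\mu_2$.

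\medskip
An atomless measure must fall under the second possibility, which proves (ii). We have also shown that a conformal measure with an atom is purely atomic.

\subsection{The atomic case}

It remains to locate the atoms. The chain rule gives
\begin{equation}\label{V}
V(gx)\,g'(x)=V(x).
\end{equation}
The following statement is a version of Lemma~\ref{mass} for a single point.

\begin{proposition}\label{separation}
There is $\eta>0$ such that every open arc $J=(a,b)$ which meets $\Lambda$ satisfies
\[ |J|\,\max(V(a),V(b))\ge\eta. \]
\end{proposition}

\begin{proof}
Let $\eta>0$ be small. The constants below do not depend on it. Call an arc \emph{bad} if it meets $\Lambda$ and violates the inequality. A bad arc has length less than $\eta$. Suppose that bad arcs exist, and choose one, $J$, with $n=n(J)$ as small as possible.

In the landing chain of $J$, let $\xi_n$ be an endpoint of $J$ at distance $M_n$ from $p_n$. Let $\xi_k$ be the corresponding endpoint of $J_k$. Put
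\[ d_k=|\xi_k-p_k|\ge M_k,\qquad Q_k=\frac{V(\xi_k)\,d_k^2}{r_k}. \]
Since $r_n\asymp M_n=d_n$, we have $Q_n\le C_1\eta$ for some constant $C_1$. Since $r_0=M_0\le d_0$, Lemma~\ref{fixed} gives $Q_0\ge V(\xi_0)d_0\gtrsim1$. By \eqref{V}, and by \eqref{cr2} for $s_k^{-1}$,
\begin{equation}\label{Q}
|\log(Q_{k-1}/Q_k)|\le C_0\,d_k^2.
\end{equation}
We show by descending induction that $Q_k\le2C_1\eta$ for all $k$. For $k=0$ and small $\eta$ this is a contradiction.

Assume that $Q_i\le2C_1\eta$ for $k\le i\le n$. In view of \eqref{Q}, it is enough to prove
\begin{equation}\label{squares}
\sum_{i=k}^nd_i^2\lesssim\sqrt\eta.
\end{equation}
The last term is at most $\eta^2$. Divide the indices $k\le i<n$ into groups by the conditions
\[ h/2<M_i\le h,\qquad v\le V(\xi_i)<2v, \]
where $h\le1$ and $v\ge1$ are powers of $2$. Within a group the points $p_i$ are $h/2$-separated. The induction hypothesis gives $d_i\le d$, where
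\[ d^2=C_2\,\eta h/v \]
for a constant $C_2$. If the group is nonempty, then $h<2d$, because $M_i\le d_i$. We claim that each group contributes $\lesssim d$ to the sum.

If $d\ge\eta/(8v)$, we use that the group has at most $2/h$ members. Its contribution is at most $2d^2/h=2C_2\eta/v\le16C_2d$.

Now let $d<\eta/(8v)$, and consider an arc of length $\eta/(4v)$. Suppose that it contains three points $p_i<p_l<p_j$ of the group, with both consecutive distances greater than $d$. Then the arc $J'=(\xi_i,\xi_j)$ contains $p_l$ and has length less than $\eta/(2v)$. So $J'$ is bad and $n(J')\le l<n$, contrary to the choice of $J$.

The points of the group in our arc are therefore covered by two closed arcs of length $d$, and there are $\lesssim d/h$ of them. The circle is covered by $\lesssim v/\eta$ arcs of length $\eta/(4v)$. So the group contributes
\[ \lesssim\frac v\eta\cdot\frac dh\cdot d^2=C_2\,d, \]
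as claimed. Summing $d\asymp\sqrt{\eta h/v}$ over $h$ and $v$ gives \eqref{squares}.
\end{proof}

By Proposition~\ref{separation}, an arc of length less than $\eta/v$ cannot contain three points of $\Lambda$ at which $V\le v$. Hence
\begin{equation}\label{count}
\#\{x\in\Lambda:V(x)\le v\}\lesssim v\qquad(v\ge1).
\end{equation}
If $V(x)<\infty$, choose $g$ with $g'(x)\ge V(x)/2$. Then $V(gx)\le2$ by \eqref{V}. So every orbit in $\Lambda$ on which $V$ is finite meets the finite set $\Lambda\cap\{V\le2\}$. This set contains the non-expandable points of $\Lambda$, and (iii) is proved.

Finally, let $\mu$ be a $\delta$-conformal measure with an atom. We know that $\mu$ is purely atomic and that $\delta>0$. At any atom $x$ we have $g'(x)^\delta\mu\{x\}=\mu\{gx\}\le1$ for all $g$, so $V(x)<\infty$. Thus $\mu$ is carried by ${\cal O}_1\cup\dots\cup{\cal O}_m$.

By \eqref{V}, a probability measure on this union is $\delta$-conformal exactly when its masses on each orbit are proportional to $V^{-\delta}$. By \eqref{count}, the sums $\sum_{x\in{\cal O}_i}V(x)^{-\delta}$ are finite for $\delta>1$. This proves (iv), and Theorem~\ref{main} follows. \hfill$\Box$

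\end{document}
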